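\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\bm{1}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Diagonal quintic forms in sixteen variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11D72; Secondary 11L15, 11P05, 11P55}
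\keywords{Quintic form, circle method, Waring's problem, large values, efficient differencing}

\begin{abstract}
We prove that every diagonal quintic form over $\ZZ$ in $16$ variables has a nontrivial integral zero.
This is best possible.
We also lower the bound for $G(5)$ in Waring's problem from $17$, due to Vaughan and Wooley, to $16$.
Both results come from a large values estimate, in which we compare the fibres of many dilations at once.
\end{abstract}

\maketitle

\section{Introduction}
\label{SEC:intro}

Fix an odd integer $k\ge 3$, and let $F=c_1x_1^k+\dots+c_sx_s^k$, where $c_1,\dots,c_s\in\ZZ\setminus\{0\}$.
Let $G^\ast(k)$ be the least $s$ for which every such $F$ has a zero in $\ZZ^s\setminus\{\bm 0\}$.
Let $\Gamma^\ast(k)$ be the least $s$ for which every such $F$ has a nontrivial zero over every $\QQ_p$.
Clearly $G^\ast(k)\ge\Gamma^\ast(k)$, and the Hasse principle predicts that
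\begin{equation}
\label{EQN:conjecture}
G^\ast(k)=\Gamma^\ast(k).
\end{equation}
The systematic study of these numbers goes back to Davenport and Lewis \cite{DL63}.
Baker \cite{Bak89} proved \eqref{EQN:conjecture} for $k=3$, where both sides equal $7$.

In the next degree, Gray \cite{Gra58} showed that $\Gamma^\ast(5)=16$.
The lower bound comes from the $11$-adically anisotropic form
\begin{equation}
\label{EQN:anisotropic}
\sum_{0\le i\le 4}11^i(x_i^5+2y_i^5+4z_i^5).
\end{equation}
Upper bounds for $G^\ast(5)$ run parallel to those for $G(5)$, the least $s$ such that every large integer is a sum of at most $s$ positive fifth powers.
Here Vaughan \cite{Vau89} reached $19$ variables, Br\"udern \cite{Bru90} reached $18$, and Vaughan and Wooley \cite{VW95} reached $17$.
We close the remaining gap in \eqref{EQN:conjecture} for $k=5$.

\begin{theorem}
\label{THM:forms}
Every diagonal quintic form over $\ZZ$ in at least $16$ variables has a nontrivial integral zero.
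Thus $G^\ast(5)=16$.
\end{theorem}

\begin{theorem}
\label{THM:waring}
Every sufficiently large integer is a sum of $16$ positive fifth powers.
Thus $G(5)\le 16$.
\end{theorem}

The exponent in \cite{VW95} for the sixteenth moment of a smooth quintic Weyl sum exceeds the conjectured value $11$ by about $0.08$, so we need to save a power.
For larger degrees there has been rapid recent progress.
Chow and Dietmann \cite{CD26} proved $G(k)\ll k$, and Davidson \cite{Dav26} obtained explicit linear bounds, along with $G(7)\le 30$ and $G(8)\le 38$.
To our knowledge, however, $17$ has remained the record in degree $5$.

To state our main estimate, we need some notation.
Let $Z$ be large, and let $\cP$ be the set of primes $p\in(Z,2Z]$ with $p\equiv 2\bmod{15}$.
For integers $u\ge 0$, let $\EE_{m\sim u}$ denote the average over $m=p_1\cdots p_u$, where $(p_1,\dots,p_u)$ runs over $\cP^u$.
For integers $r\ge 0$ and reals $\rho>0$, let
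\begin{equation}
\label{EQN:define-f}
f_r(\alpha):=\EE_{1\le y\le Z}\,\EE_{m\sim r}\,e(\alpha y^5m^5),
\qquad
E_r(\rho):=\{\alpha\in\TT:|f_r(\alpha)|\ge\rho\},
\end{equation}
where $\TT:=\RR/\ZZ$.
Define eight pairs $(t_\nu,\Delta_\nu)$ as follows:
\begin{equation*}
\begin{array}{c|cccccccc}
\nu&0&1&2&3&4&5&6&7\\ \hline
t_\nu&6.01&7.41&8.45&9.2&10.42&11.3&12.04&15.9\\
\Delta_\nu&2&1.52&1.2&1&0.73&0.56&0.44&0
\end{array}
\end{equation*}

\begin{theorem}
\label{THM:large-values}
There is an absolute constant $C\in\ZZ_{\ge 1}$ such that for all $r\ge 0$, $\rho>0$, and $0\le\nu\le 7$, the measure of $E_r(\rho)$ satisfies
\begin{equation}
\label{INEQ:large-values}
|E_r(\rho)|\ll_{r,\eps}\rho^{-t_\nu}Z^{(\Delta_\nu-5)r+C+\eps}.
\end{equation}
\end{theorem}

The applications use only $\nu=7$, where what matters is that $t_7<16$ and $\Delta_7=0$.
The other pairs support an induction on $r$.

The induction rests on the identity $f_r(\alpha)=\EE_{m\sim u}f_{r-u}(m^5\alpha)$.
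If $f_r$ is large at $\alpha$, then $f_{r-u}$ is large at $m^5\alpha$ for many $m$.
So one needs to know how many points of $E_r(\rho)$ can lie in a fibre of $\alpha\mapsto m^5\alpha$.
This is the viewpoint of \cite{CD26}, where $u$ is chosen in terms of $\rho$ and each fibre is controlled by a Gram matrix estimate.
Write $\rho=Z^{-a}$.
We use two arguments, according to the size of $r/a$.

When $r/a\le 8.8$, we use the efficient differencing method of \cite{Vau89,Woo92,VW95}, with up to three differences.
We apply it to one level set at a time, instead of to a moment, so that all of the differencing parameters can depend on $r/a$.

When $r/a\ge 8.8$, we apply the Hal\'asz--Montgomery method \cite{Mon71} to the union, over all $m$, of the fibres through a given point.
There are nearly $Z^u$ of these fibres, and yet together they contain at most about $\rho^{-2}$ points of $E_r(\rho)$.
Once $Z^u>\rho^{-2}$, a typical fibre therefore contains just one large value, and we can pass from $r$ to $r-1$ with no loss in the exponent.
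This is what produces $\Delta_7=0$.

The paper is arranged as follows.

\S\ref{SEC:local} recalls why $\Gamma^\ast(5)=16$.

\S\ref{SEC:dilation} sets up the passage from $f_r$ to $f_{r-u}$.

\S\ref{SEC:differencing} and \S\ref{SEC:fibres} develop the two arguments just described.

\S\ref{SEC:induction} combines them to prove Theorem~\ref{THM:large-values}.

\S\ref{SEC:very-large} treats bounded $a$, where the factor $Z^C$ in \eqref{INEQ:large-values} is too costly.

\S\ref{SEC:circle} deduces Theorems~\ref{THM:forms} and~\ref{THM:waring}.

\subsection{Conventions}

As usual, $e(t):=e^{2\pi it}$, and $\one$ denotes an indicator.
Integrals with no stated domain are over $\TT$.
Implied constants may depend on $r$ and $F$, unless we call them absolute, and $Z$ is always large in terms of $r$ and $F$.
We write $U\lesssim V$ if $|U|\ll_\eps Z^\eps V$ for every $\eps>0$.

Since $\#\cP\asymp Z/\log Z$, a given product of $i$ primes of $\cP$ divides a random $m\sim u$ with probability $\lesssim Z^{-i}$, for $u\le r$.
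If $B\subseteq\cP$, then $(m,B)=1$ means that no prime of $B$ divides $m$.
Finally, let $X:=Z(2Z)^r$.
Then
\begin{equation}
\label{EQN:coefficients}
f_r(\alpha)=X^{-1}\sum_{1\le x\le X}\theta_0(x)e(\alpha x^5),
\qquad\text{where } 0\le\theta_0(x)\lesssim 1.
\end{equation}

\section{Local background}
\label{SEC:local}

We include a short proof of Gray's result.
It uses Vosper's theorem \cite{Vos56}: if $A,A'\subseteq\FF_p$ each have at least two elements, and $\#(A+A')=\#A+\#A'-1\le p-2$, then $A$ and $A'$ are arithmetic progressions with the same common difference.

\begin{proposition}[\cite{Gra58}]
\label{PROP:local}
We have $\Gamma^\ast(5)=16$.
\end{proposition}

\begin{proof}
The fifth powers modulo $11$ are $0,\pm1$, so $11\mid x^5+2y^5+4z^5$ forces $11\mid x,y,z$.
Hence \eqref{EQN:anisotropic} has no nontrivial zero over $\QQ_{11}$.

Now let $s=16$, and fix $p$.
After rescaling the variables, we have $0\le v_p(c_i)\le 4$ for all $i$.
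Let $s_j:=\#\{i:v_p(c_i)=j\}$.
Multiplying $F$ by $p$ and rescaling again permutes the $s_j$ cyclically.

\emph{Case 1: $p\ne 5$.}
We may assume that $c_1,\dots,c_4$ are units.
By Hensel's lemma, it suffices to find a nontrivial zero of $c_1x_1^5+\dots+c_4x_4^5$ over $\FF_p$.
Let $H:=(\FF_p^\times)^5$, and note that $-1\in H$.
If two of the cosets $c_1H,\dots,c_4H$ coincide, we are done.
Otherwise $H$ has index $5$.
Let $A_i:=c_iH\cup\{0\}$.
Then $A_1+A_2$ is a union of $\{0\}$ and cosets of $H$, including $c_1H$ and $c_2H$.
If there were no third coset, then by Vosper's theorem $A_1$ and $A_2$ would be translates of each other.
Both are symmetric about $0$, so this would give $A_1=A_2$, which is false.
So $A_1+A_2$ contains three of the five cosets, as does $A_3+A_4$.
The two sets thus share a nonzero element, and we get the required zero.

\emph{Case 2: $p=5$.}
Since $1+25\ZZ_5\subseteq(\ZZ_5^\times)^5$, it suffices to find a zero modulo $25$ with some $c_ix_i$ a unit.
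If some $s_j\ge 5$, we may assume $s_0\ge 5$.
Two of the $32$ subset sums of five unit coefficients then agree modulo $25$, and we subtract them.
If every $s_j\le 4$, we can arrange that $s_0\ge 2$ and $s_1\ge 1$.
Since $x^5\equiv x\bmod 5$, we may choose two unit terms with sum divisible by $5$, and cancel that sum modulo $25$ using a coefficient of valuation $1$.
\end{proof}

\section{Large values under dilation}
\label{SEC:dilation}

Throughout \S\S\ref{SEC:dilation}--\ref{SEC:fibres}, fix $r\ge 1$, and let $b\ge r$ be an integer that is sufficiently large in terms of $r$.
The letters $s$, $u$ now denote integers with $0\le u\le s\le r$.
We will need to avoid a bounded number of primes, depending on $\alpha$, when choosing $m$.

\begin{definition}
\label{DEFN:regular}
Let $E_s^\ast(\rho)$ be the set of $\alpha\in E_s(\rho)$ such that for all $u\le s$, and all $B\subseteq\cP$ with $\#B\le b$, we have
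\begin{equation}
\label{INEQ:regular}
\bigl|\EE_{m\sim u}\one_{(m,B)=1}f_{s-u}(m^5\alpha)\bigr|\ge\rho/2.
\end{equation}
\end{definition}

Let $Y:=Z/(\log Z)^2$.

\begin{lemma}
\label{LEM:irregular}
Let $\alpha\in E_s(\rho)\setminus E_s^\ast(\rho)$.
Then $d^5\alpha\in E^\ast_{s-i}(Y^i\rho)$ for some $1\le i\le s$ and some product $d$ of $i$ primes of $\cP$.
\end{lemma}

\begin{proof}
Take $u$, $B$ for which \eqref{INEQ:regular} fails, and expand $\one_{(m,B)=1}=\prod_{j\le u}(1-\one_{p_j\in B})$.
The average in \eqref{INEQ:regular} becomes $f_s(\alpha)$ plus $O(1)$ terms $\pm(\#\cP)^{-i}f_{s-i}(d^5\alpha)$, with $i$, $d$ as in the statement.
One of these terms has size $\gg\rho$, and then $d^5\alpha\in E_{s-i}(Y^i\rho)$.
If $d^5\alpha\notin E^\ast_{s-i}(Y^i\rho)$, repeat the argument.
\end{proof}

For each $i$, there are at most $Z^i$ possibilities for $d$.
Next, let
\begin{equation*}
w_{s,\rho}:=\rho^{-1}|f_s|\,\one_{E_s(\rho/4)},
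\qquad
M_s(\rho):=\int w_{s,\rho}(\beta)^2\,d\beta.
\end{equation*}
If \eqref{INEQ:large-values} holds for the index $s$ and all $\rho$, then dyadic summation gives
\begin{equation}
\label{INEQ:M-bound}
M_s(\rho)\lesssim\rho^{-t_\nu}Z^{(\Delta_\nu-5)s+C},
\end{equation}
since $t_\nu>2$.
Also, if $\alpha\in E_s^\ast(\rho)$ and $\#B\le b$, then \eqref{INEQ:regular} implies
\begin{equation}
\label{INEQ:descent}
\EE_{m\sim u}\one_{(m,B)=1}\,w_{s-u,\rho}(m^5\alpha)\ge 1/4.
\end{equation}

\begin{lemma}
\label{LEM:collisions}
Let $S\subseteq E_r^\ast(\rho)$ be measurable.
To each $\alpha\in S$, measurably assign a set $B(\alpha)\subseteq\cP$ of size at most $b$.
Let $S_m:=\{\alpha\in S:(m,B(\alpha))=1\}$, and suppose that
\begin{equation*}
\EE_{m\sim u}\int_{S_m}\#\{\alpha'\in S_m:m^5\alpha'=m^5\alpha\}\,d\alpha\le R|S|.
\end{equation*}
Then $|S|\le 16RZ^{-5u}M_{r-u}(\rho)$.
\end{lemma}

\begin{proof}
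Let $N_m(\beta):=\#\{\alpha\in S_m:m^5\alpha=\beta\}$.
Integrating \eqref{INEQ:descent} over $S$ gives
\begin{equation*}
|S|/4\le\EE_{m\sim u}\int w_{r-u,\rho}(\beta)\,m^{-5}N_m(\beta)\,d\beta.
\end{equation*}
Now apply Cauchy's inequality, noting that $\int m^{-10}N_m(\beta)^2\,d\beta=m^{-5}\int_{S_m}N_m(m^5\alpha)\,d\alpha$ and $m\ge Z^u$.
\end{proof}

\section{Differencing at a fixed level}
\label{SEC:differencing}

Fix $\ell\in\{1,2,3\}$ and integers $1\le u_1,\dots,u_\ell\le r$.
Let $v_j:=u_1+\dots+u_j$, with $v_0:=0$, and let $H_j:=XZ^{-5u_j}$.

\subsection{The differenced sums}

Given positive integers $h_j$, $m_j$, let
\begin{equation*}
\Psi_0(x):=x^5,
\qquad
\Psi_j(x):=m_j^{-5}\bigl(\Psi_{j-1}(x+h_jm_j^5)-\Psi_{j-1}(x)\bigr).
\end{equation*}
Then $\Psi_j$ has degree $5-j$ and nonnegative integer coefficients.
In terms of $\xi_i:=h_im_i^5$ and $z:=2x+\xi_1+\dots+\xi_j$, we have
\begin{equation}
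\label{EQN:Psi}
\begin{split}
16\Psi_1&=h_1\bigl((\xi_1^2+5z^2)^2-20z^4\bigr),\\
2\Psi_2&=5h_1h_2z(z^2+\xi_1^2+\xi_2^2),\\
\Psi_3&=5h_1h_2h_3(3z^2+\xi_1^2+\xi_2^2+\xi_3^2).
\end{split}
\end{equation}

\begin{definition}
For $0\le j\le\ell$, let $\cG_j$ be the set of functions of the form
\begin{equation*}
g(\alpha)=\EE_{m_1\sim u_1}\cdots\EE_{m_j\sim u_j}\,
\frac{1}{XH_1\cdots H_j}\sum_{\substack{1\le h_i\le H_i\\(1\le i\le j)}}\,\sum_{1\le x\le X}
\theta(x,\bm h,\bm m)\,e(\alpha\Psi_j(x)),
\end{equation*}
where the coefficients $\theta(x,\bm h,\bm m)$ are complex numbers of modulus at most $1$.
\end{definition}

The next lemma is of the same kind as the auxiliary mean square estimates in \cite{Vau89,VW95}.

\begin{lemma}
\label{LEM:mean-square}
If $\ell=3$, assume $u_1+u_2+4u_3\le r$.
Then $\int|g|^2\lesssim Z^{4v_\ell-(\ell+1)r}$ for all $g\in\cG_\ell$.
\end{lemma}

\begin{proof}
We may assume that every $H_i\ge 1$, or else $g=0$.
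Let $T:=X\prod_iH_iZ^{u_i}$, so that $T\ge Z^{(\ell+1)r-4v_\ell}$.
There are $O(T)$ tuples $(x,\bm h,\bm m)$, each with weight $\lesssim T^{-1}$ in $g$.
It thus suffices to show that $\lesssim T$ pairs of tuples give equal values of $\Psi_\ell$.
These values are positive and at most $X^{O(1)}$.
So by \eqref{EQN:Psi} and the divisor bound, each value allows $\lesssim 1$ choices of $\bm h$.

If $\ell=1$, the value and $h_1$ allow $\lesssim 1$ choices of $(z,\xi_1)$, since an equation $U^2-20V^2=N\ne 0$ has $\lesssim 1$ solutions with $|U|,|V|\le X^{O(1)}$.
If $\ell=2$, they allow $\lesssim 1$ choices of $z$, and then $\lesssim 1$ choices of $(\xi_1,\xi_2)$.
This settles both cases.

If $\ell=3$, Cauchy's inequality reduces us to pairs with the same $\bm h$.
So we must count solutions to
\begin{equation*}
3(z^2-z'^2)=\sum_{1\le i\le 3}h_i^2\bigl((m_i')^{10}-m_i^{10}\bigr).
\end{equation*}
By the divisor bound, those with $z\ne z'$ number $\lesssim H_1H_2H_3Z^{2v_3}\le T$.
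Now let $z=z'$, for which there are $O(X)$ choices.
If $m_3=m_3'$, then $(\bm h,\bm m)$ determines $h_1^2(m_1')^{10}+h_2^2(m_2')^{10}$, and we get $\lesssim T$ solutions.
If $m_3\ne m_3'$, then $(h_i,m_i,m_i')_{i\le 2}$ allows $\lesssim 1$ choices of $(h_3,m_3,m_3')$.
We then get $\lesssim XH_1H_2Z^{2v_2}$ solutions, and $XH_1H_2Z^{2v_2}\le T$ because $v_2+4u_3\le r$.
\end{proof}

\subsection{One differencing step}

Let
\begin{equation*}
J_j(s,\rho):=\sup_{q\in\ZZ_{\ge 1}}\,\sup_{g\in\cG_j}\int\one_{E_s(\rho)}(q\alpha)\,|g(\alpha)|^2\,d\alpha\le 1.
\end{equation*}
Define $J_j^\ast(s,\rho)$ in the same way, with $E_s^\ast$ in place of $E_s$.
The parameter $q$ absorbs the dilations in Lemma~\ref{LEM:irregular}, so that
\begin{equation}
\label{INEQ:J-to-J*}
J_j(s,\rho)\le\sum_{0\le i\le s}Z^iJ_j^\ast(s-i,Y^i\rho).
\end{equation}

\begin{lemma}
\label{LEM:step}
Let $0\le j<\ell$, and suppose $u:=u_{j+1}\le s$.
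Then
\begin{equation*}
J_j^\ast(s,\rho)\ll X^{-1}M_{s-u}(\rho)+Z^{-5u}M_{s-u}(\rho)^{1/2}J_{j+1}(s-u,\rho/4)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $q\ge 1$ and $g\in\cG_j$.
Let $S:=\{\alpha:q\alpha\in E_s^\ast(\rho)\}$, $w:=w_{s-u,\rho}$, and $J^\ast:=J_j^\ast(s,\rho)$.
As in \cite{Woo92}, we first remove the terms in which $x$ is singular modulo a prime factor of the new modulus.

In each term of $g$, the derivative $\Psi_j'(x)$ is a positive integer of size at most $X^{O(1)}$.
So it has at most $\omega$ prime factors in $\cP$, for some $\omega$ depending only on $r$.
For square-free $d>1$ composed of primes of $\cP$, let $g^{(d)}$ be the part of $g$ with $d\mid\Psi_j'(x)$.
Let $\Sigma:=\sum_d|g^{(d)}|^2$.
For any choice of signs, we have $2^{-\omega}\sum_d\pm g^{(d)}\in\cG_j$.
Averaging over the signs gives
\begin{equation}
\label{INEQ:square-function}
\int_S\Sigma(\alpha)\,d\alpha\le 4^\omega J^\ast.
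\end{equation}

Let $\eta:=2^{-r-\omega-1}$.
Given $\alpha\in S$, let $B$ be the set of primes dividing some $d$ for which $|g^{(d)}(\alpha)|^2>\eta^2\Sigma(\alpha)$.
Then $\#B\le\omega\eta^{-2}\le b$.
For $m\sim u$, let $g_m$ be the part of $g$ with $\gcd(\Psi_j'(x),m)=1$.
If $(m,B)=1$, then $|g(\alpha)-g_m(\alpha)|\le 2^r\eta\,\Sigma(\alpha)^{1/2}$ by inclusion-exclusion, whence
\begin{equation*}
|g(\alpha)|^2-\tfrac12 4^{-\omega}\Sigma(\alpha)\le 2|g_m(\alpha)|^2.
\end{equation*}
Average this over $m$ using \eqref{INEQ:descent} at the point $q\alpha$, and then integrate over $S$.
By \eqref{INEQ:square-function}, we get
\begin{equation}
\label{INEQ:nonsingular}
\int_S|g(\alpha)|^2\,d\alpha\le\tfrac12J^\ast+8\,\EE_{m\sim u}\int w(qm^5\alpha)\,|g_m(\alpha)|^2\,d\alpha.
\end{equation}

The weight $w(qm^5\alpha)$ has period $m^{-5}$, so we may replace $|g_m(\alpha)|^2$ with its average over the shifts $\alpha\mapsto\alpha+l/m^5$.
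Use Cauchy's inequality to bring $h_1,\dots,h_j$ and $m_1,\dots,m_j$ outside the square.
For fixed values of these variables, let $\theta(x)$ denote the coefficients of $g_m$, extended by zero.
By Hensel's lemma, a congruence $\Psi_j(x)\equiv n\bmod{m^5}$ has at most $5^r$ solutions with $\gcd(\Psi_j'(x),m)=1$.
So by orthogonality and Cauchy's inequality,
\begin{equation*}
\EE_{l\bmod m^5}\Bigl|\sum_x\theta(x)e\bigl((\alpha+l/m^5)\Psi_j(x)\bigr)\Bigr|^2
\le 5^r\sum_{x_0\bmod m^5}\Bigl|\sum_{x\equiv x_0\bmod m^5}\theta(x)e(\alpha\Psi_j(x))\Bigr|^2.
\end{equation*}
Let $h_{j+1}:=h$ and $m_{j+1}:=m$.
The last sum over $x_0$ is at most
\begin{equation*}
X+2\Re\sum_{1\le h\le H_{j+1}}\sum_x\theta(x+hm^5)\overline{\theta(x)}\,e(m^5\alpha\Psi_{j+1}(x)).
\end{equation*}
Substitute $\beta=m^5\alpha$, and then average over $m$.
Since $H_{j+1}/X=Z^{-5u}$, the last term of \eqref{INEQ:nonsingular} is
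\begin{equation*}
\ll\int w(q\beta)\bigl(X^{-1}+Z^{-5u}|\tilde g(\beta)|\bigr)\,d\beta
\end{equation*}
for some $\tilde g\in\cG_{j+1}$.
Now $w\le 4w^2$, and $w$ is supported on $E_{s-u}(\rho/4)$.
The lemma follows from Cauchy's inequality, once we take the supremum over $q$, $g$ in \eqref{INEQ:nonsingular}.
\end{proof}

\subsection{Iterating}

Given $a\ge 0$ and $\nu_1,\dots,\nu_\ell\in\{0,\dots,7\}$, let $n_j:=t_{\nu_j}a+\Delta_{\nu_j}(r-v_j)$.
Define $K_\ell,\dots,K_0$ by
\begin{equation}
\label{EQN:recursion}
K_\ell:=(4-\ell)r-v_\ell,
\qquad
K_{j-1}:=\max\bigl(n_j+5u_j-r,\ \tfrac12(n_j+K_j)\bigr).
\end{equation}

\begin{proposition}
\label{PROP:differencing}
Assume \eqref{INEQ:large-values} for all indices less than $r$.
Suppose $v_\ell\le r-a-1$, and if $\ell=3$, suppose also that $u_1+u_2+4u_3\le r$.
Then $|E_r(Z^{-a})|\lesssim Z^{2a+K_0-5r+C}$.
\end{proposition}

\begin{proof}
Let $\rho_{j,i}:=4^{-j}Y^iZ^{-a}$, and let
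\begin{equation*}
\cJ_j:=\max_{0\le i\le a+1}J_j(r-v_j-i,\rho_{j,i}).
\end{equation*}
We claim that $\cJ_j\lesssim Z^{K_j-5(r-v_j)+C}$.
For $j=\ell$, this follows from Lemma~\ref{LEM:mean-square}.

Suppose the claim holds for some $j\ge 1$.
If $a+1<i\le r$, then $\rho_{j-1,i}>1$, so the corresponding level sets are empty.
Thus \eqref{INEQ:J-to-J*} gives
\begin{equation*}
\cJ_{j-1}\le\sum_{0\le i\le a+1}Z^iJ_{j-1}^\ast(r-v_{j-1}-i,\rho_{j-1,i}).
\end{equation*}
Let $M:=Z^{n_j-5(r-v_j)+C}$.
Since $t_\nu+\Delta_\nu\ge 8$ for all $\nu$, the bound \eqref{INEQ:M-bound} gives $M_{r-v_j-i}(\rho_{j-1,i})\lesssim Z^{-3i}M$.
So by Lemma~\ref{LEM:step},
\begin{equation*}
\cJ_{j-1}\lesssim Z^{-r}M+Z^{-5u_j}M^{1/2}\cJ_j^{1/2}.
\end{equation*}
By \eqref{EQN:recursion}, this proves the claim for $j-1$.
Finally, $Z^{-2a}|E_r(Z^{-a})|\lesssim\cJ_0$ by \eqref{EQN:coefficients}.
\end{proof}

\section{Comparing fibres for different moduli}
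\label{SEC:fibres}

Let $\Omega$ be the group of $\gamma\in\QQ/\ZZ$ whose denominators are composed of primes of $\cP$.
For $\gamma\in\Omega$, let $d(\gamma)$ be the least positive integer with $d(\gamma)^5\gamma=0$.
Then $m^5\gamma=0$ if and only if $d(\gamma)\mid m$.
The \emph{height} of $\gamma$ is the number of prime factors of $d(\gamma)$, counted with multiplicity.

\subsection{An exponential sum}

We use the $q$-analog of van der Corput's method; cf.~\cite{HB78}.
This is where the congruence $p\equiv 2\bmod{15}$ is needed.

\begin{lemma}
\label{LEM:gram}
Let $D$ be a product of at most $2r$ primes of $\cP$.
Let $\gcd(c,q)=1$, where $q\mid D^5$.
Then
\begin{equation*}
X^{-1}\sum_{1\le x\le X:\,\gcd(x,D)=1}e(cx^5/q)
\lesssim q^{-1}\one_{q\textnormal{ is square-free}}+Zq^{1/6}X^{-1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\psi_0(x):=x^5$, and for integers $\xi\ne 0$, let $\psi_\xi(x):=((x+\xi)^5-x^5)/\xi$.
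Then $\psi_0''=20x^3$, and $\psi_\xi''=5((2\xi+3x)^2+3x^2)$ for $\xi\ne 0$.
If $p\in\cP$ and $p\nmid x$, then $p\nmid\psi_\xi''(x)$ in either case, because $-3$ is not a square modulo $p$.
Hence for $Q\mid q$, $\gcd(c',Q)=1$, and $l\in\ZZ$, we have
\begin{equation*}
S(l):=\sum_{x\bmod Q:\,\gcd(x(x+\xi),Q)=1}e\bigl((c'\psi_\xi(x)+lx)/Q\bigr)\ll Q^{1/2}.
\end{equation*}
Indeed, $S(l)$ factors over the $O(1)$ primes dividing $Q$.
For a prime modulus, we use the Weil bound.
For a higher prime power, we use stationary phase, as there are at most four critical points modulo $p$ and all are nondegenerate.

Let $I\subseteq[1,X]$ be an interval.
By inclusion-exclusion at the primes dividing $D$ but not $Q$, followed by completion of sums, we get
\begin{equation}
\label{INEQ:completion}
\sum_{x\in I:\,\gcd(x(x+\xi),D)=1}e(c'\psi_\xi(x)/Q)\lesssim XQ^{-1}|S(0)|+Q^{1/2}.
\end{equation}
If $\xi=0$, then $S(0)=\mu(Q)$, since $x\mapsto x^5$ permutes the units modulo $Q$.
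This proves the lemma for $q\le X^{3/2}$, where $q^{1/2}X^{-1}\le q^{1/6}X^{-1/2}$.

Now let $q>X^{3/2}$, and write $q=q_1q_2$ with $q^{1/3}\le q_1\le 2Zq^{1/3}$.
Let $W$ denote the sum over $x$ in the lemma.
Apply Cauchy's inequality over the residue classes modulo $q_1$, and then use \eqref{INEQ:completion} with $\xi=hq_1$ and $Q=q_2/\gcd(h,q_2)$.
This gives
\begin{equation*}
|W|^2\lesssim Xq_1+q_1\sum_{1\le h\le X/q_1}\bigl(X\gcd(h,q_2)^{1/2}q_2^{-1/2}+q_2^{1/2}\bigr)
\lesssim Xq_1+X^2q_2^{-1/2}+Xq_2^{1/2}.
\end{equation*}
The right-hand side is $\ll ZXq^{1/3}$, which suffices.
\end{proof}

\subsection{Large values around a point}

For the rest of \S\ref{SEC:fibres}, let $\rho=Z^{-a}$ with $a\ge 0$, and assume
\begin{equation}
\label{COND:u}
0\le 10u\le 3r-12a-6.
\end{equation}

\begin{lemma}
\label{LEM:halasz}
For each $\alpha\in\TT$, there are $\lesssim\rho^{-2}$ elements $\gamma\in\Omega$ of height $u$ with $\alpha+\gamma\in E_r^\ast(\rho)$.
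\end{lemma}

\begin{proof}
It suffices to bound the size $N$ of a set of such $\gamma$ for which the integers $d(\gamma)$ all have the same number of distinct prime factors.
Apply \eqref{INEQ:regular} to all $r$ prime variables, with $B$ the set of primes dividing $d(\gamma)$.
Since $y\le Z$ in \eqref{EQN:define-f}, we get
\begin{equation*}
\Bigl|X^{-1}\sum_{1\le x\le X:\,\gcd(x,d(\gamma))=1}\theta_0(x)e((\alpha+\gamma)x^5)\Bigr|\ge\rho/2.
\end{equation*}
Sum over $\gamma$, and apply Cauchy's inequality in $x$, to obtain
\begin{equation}
\label{INEQ:halasz}
N^2\rho^2\lesssim\sum_{\gamma,\gamma'}\Bigl|X^{-1}\sum_{1\le x\le X:\,\gcd(x,d(\gamma)d(\gamma'))=1}e((\gamma-\gamma')x^5)\Bigr|.
\end{equation}
The denominator $q$ of $\gamma-\gamma'$ is $\ll Z^{10u}$.
So $Zq^{1/6}X^{-1/2}\ll\rho^2Z^{-1/2}$, by \eqref{COND:u}.

It remains to sum the first term in Lemma~\ref{LEM:gram}.
Fix $\gamma$ and a square-free $q$, and suppose that exactly $i$ primes divide $q$ but not $d(\gamma)$.
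These are precisely the primes dividing $d(\gamma')$ but not $d(\gamma)$.
So there are also exactly $i$ primes dividing $d(\gamma)$ but not $d(\gamma')$.
Each of the latter divides $q$, and at each of them $\gamma-\gamma'$ has the same primary component as $\gamma$.
Therefore there are $\ll qZ^{-i}$ choices of $\gamma'$.
For each $i\le r$, there are $\ll Z^i$ choices of $q$.
So $\sum_{\gamma'}q^{-1}\one_{q\text{ is square-free}}\ll 1$.

Thus \eqref{INEQ:halasz} gives $N^2\rho^2\lesssim N+N^2\rho^2Z^{-1/2}$, and the lemma follows.
\end{proof}

\subsection{Passing to a core}

Lemma~\ref{LEM:halasz} is most efficient for shifts of the full height $u$, because a shift of smaller height lies in the fibres of many $m$.
To handle smaller heights, we pass to a subset in which every shift can be extended in many ways.

\begin{proposition}
\label{PROP:fibres}
Under \eqref{COND:u}, we have
\begin{equation*}
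|E_r^\ast(\rho)|\lesssim Z^{-5}M_{r-1}(\rho)+\one_{u<2a+1}\,Z^{2a-6u}M_{r-u}(\rho).
\end{equation*}
\end{proposition}

\begin{proof}
For $p\in\cP$, call distinct $\alpha,\alpha'\in\TT$ \emph{$p$-neighbors} if $p^5\alpha=p^5\alpha'$.
Call a point $\alpha$ of a set $S$ \emph{loose in $S$} if there is a set $B\subseteq\cP$, with $\#B\le r$, such that
\begin{equation*}
\sum_{p\in\cP\setminus B}\#\{\text{$p$-neighbors of $\alpha$ in $S$}\}\le Z.
\end{equation*}
Starting with $E_r^\ast(\rho)$, remove all loose points, and repeat.
The process acts separately on the cosets of a finite subgroup of $\TT$, so it stops after finitely many rounds.
Let $S'$ be the set of removed points, and $S''$ the set that remains.
For $\alpha\in S'$, let $B(\alpha)$ be the first set $B$, in some fixed ordering, that witnessed its removal.
These choices are all measurable.

\emph{The removed points.}
Apply Lemma~\ref{LEM:collisions} to $S'$, with $m=p$ a single prime.
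Consider a pair of $p$-neighbors $\alpha,\alpha'\in S'$ with $p\notin B(\alpha)\cup B(\alpha')$.
Charge the pair to the point removed first, or to both points in case of a tie.
Each point is then charged at most $Z$ times, over all $p$.
So we may take $R=1+2Z/\#\cP\lesssim 1$, and we get $|S'|\lesssim Z^{-5}M_{r-1}(\rho)$.

\emph{The core.}
Fix $\alpha\in S''$.
Let $N_i$ be the number of $\gamma\in\Omega$ of height $i$ with $\alpha+\gamma\in S''$.
Take such a $\gamma$, with $i<u$.
Since $\alpha+\gamma$ is not loose in $S''$, it has more than $Z$ neighbors $\alpha+\gamma'\in S''$ belonging to primes $p\nmid d(\gamma)$.
For these, $d(\gamma')=p\,d(\gamma)$, and $(\gamma',p)$ determines $\gamma$.
Hence $ZN_i\le(i+1)N_{i+1}$.
By Lemma~\ref{LEM:halasz}, it follows that
\begin{equation*}
N_i\lesssim Z^{2a-u+i}\qquad(0\le i\le u).
\end{equation*}
Since $N_0=1$, the set $S''$ must be empty if $u\ge 2a+1$.
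In general,
\begin{equation*}
\EE_{m\sim u}\#\{\alpha'\in S'':m^5\alpha'=m^5\alpha\}\lesssim\sum_{0\le i\le u}N_iZ^{-i}\lesssim Z^{2a-u}.
\end{equation*}
Lemma~\ref{LEM:collisions}, with every $B(\alpha)$ empty, now gives $|S''|\lesssim Z^{2a-6u}M_{r-u}(\rho)$.
\end{proof}

\section{Closing the induction}
\label{SEC:induction}

Let $\Lambda(r,a):=\min_\nu(t_\nu a+\Delta_\nu r)$.
Both $\Lambda$ and the recursion \eqref{EQN:recursion} make sense for real $r,a,u_1,\dots,u_\ell$, and are homogeneous of degree $1$.

\begin{lemma}
\label{LEM:table}
Let $2.003\le L\le 8.8$.
Then there exist $\ell\le 3$, indices $\nu_1,\dots,\nu_\ell$, and reals $u_1,\dots,u_\ell\ge 0$ such that for $(r,a)=(L,1)$, we have
\begin{equation}
\label{INEQ:table}
2+K_0\le\Lambda(L,1)-0.003,
\qquad
u_1+u_2+4u_3\le L-2.
\end{equation}
Here we put $u_j:=0$ for $j>\ell$.
\end{lemma}

\begin{proof}
For fixed $\nu_1,\dots,\nu_\ell$, the quantity $K_0$ is a convex function of $(L,u_1,\dots,u_\ell)$, while $\Lambda(L,1)$ is concave.
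So if \eqref{INEQ:table} holds at two points, it holds on the segment joining them.
The table below gives the endpoints of seven segments covering $2.003\le L\le 8.8$.
The values of $2+K_0$ are rounded up.
\begin{equation*}
\begin{array}{c|c|c|c|c}
(\nu_1,\dots,\nu_\ell)&L&(u_1,\dots,u_\ell)&2+K_0&\Lambda(L,1)\\ \hline
(0)&2.003&(0)&10.013&10.016\\
&2.9&(0.299)&11.807&11.810\\ \hline
(0,0)&2.9&(0.290,\,0.010)&11.795&11.810\\
&3.25&(0.350,\,0.090)&12.328&12.350\\ \hline
(1,1)&3.25&(0.355,\,0.088)&12.339&12.350\\
&3.75&(0.453,\,0.224)&12.937&12.950\\ \hline
(2,2)&3.75&(0.458,\,0.218)&12.941&12.950\\
&4.5&(0.615,\,0.436)&13.691&13.700\\ \hline
(3,2,2)&4.5&(0.623,\,0.450,\,0)&13.695&13.700\\
&5.2&(0.749,\,0.565,\,0.120)&14.197&14.212\\ \hline
(4,3,3)&5.2&(0.745,\,0.568,\,0.120)&14.200&14.212\\
&6.2&(0.939,\,0.748,\,0.320)&14.757&14.768\\ \hline
(5,4,3)&6.2&(0.940,\,0.748,\,0.320)&14.750&14.768\\
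&8.8&(1.454,\,1.258,\,0.840)&15.885&15.900
\end{array}
\end{equation*}
Each row is a direct evaluation of \eqref{EQN:recursion}.
For example, in the last row,
\begin{align*}
(n_1,n_2,n_3)&=(15.41376,\ 14.86424,\ 14.448),\\
(K_3,K_2,K_1,K_0)&=(5.248,\ 9.848,\ 12.35612,\ 13.88494).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:large-values}]
Let $r_0$ be a large absolute integer, and let $C:=5r_0$.
Since $|f_r|\le 1$, we may write $\rho=Z^{-a}$ with $a\ge 0$.
We prove by induction on $r$ that
\begin{equation}
\label{INEQ:goal}
|E_r(\rho)|\lesssim Z^{\Lambda(r,a)-5r+C}.
\end{equation}
The trivial bound $|E_r(\rho)|\le 1$ suffices if $r\le r_0$.
It also suffices if $r\le 2.003a$, because then $\Lambda(r,a)\ge 5r$.
So assume $r>\max(r_0,2.003a)$.

\emph{Case 1: $r\le 8.8a$.}
Then $a>r_0/8.8$ is large.
Apply Lemma~\ref{LEM:table} with $L=r/a$, and replace $u_j$ by $\lfloor au_j\rfloor+1$ for each $j\le\ell$.
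The hypotheses of Proposition~\ref{PROP:differencing} then hold, and
\begin{equation*}
2a+K_0\le\Lambda(r,a)-0.003a+O(1)
\end{equation*}
with an absolute implied constant.
So \eqref{INEQ:goal} holds, provided $r_0$ is large enough.

\emph{Case 2: $r>8.8a$.}
Then $\Lambda(r,a)=15.9a$.
By Lemma~\ref{LEM:irregular} and the inductive hypothesis with $\nu=7$,
\begin{equation*}
|E_r(\rho)\setminus E_r^\ast(\rho)|\lesssim\sum_{1\le i\le r}Z^{i+15.9(a-i)-5(r-i)+C}\ll Z^{15.9a-5r+C}.
\end{equation*}
Now apply Proposition~\ref{PROP:fibres} with $u:=\lfloor(3r-12a-6)/10\rfloor\ge 1$.
Its first term is $\lesssim Z^{15.9a-5r+C}$, by \eqref{INEQ:M-bound} with $\nu=7$.
Its second term is present only if $u<2a+1$, in which case $r\le 32a/3+9$, and so $a$ is large.
By \eqref{INEQ:M-bound} with $\nu=6$, that term is $\lesssim Z^{\kappa-5r+C}$, where
\begin{equation*}
\kappa=14.04a+0.44r-1.44u\le 15.768a+0.008r+2.31\le 15.854a+3\le 15.9a.
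\end{equation*}
This proves \eqref{INEQ:goal}.
\end{proof}

\section{Very large values}
\label{SEC:very-large}

From now on, let $P:=Z^{r+1}$.
We will use Weyl's inequality \cite[Lemma~2.4]{Vau97}: if $\gcd(l,q)=1$ and $|\alpha-l/q|\le q^{-2}$, then
\begin{equation}
\label{INEQ:Weyl}
\sum_{1\le x\le U}e(\alpha x^5)\ll_\eps U^{1+\eps}(q^{-1}+U^{-1}+qU^{-5})^{1/16}.
\end{equation}

\begin{lemma}
\label{LEM:very-large}
Let $A\ge 1$ be an integer, and let $r\ge 1000A$.
Suppose $|f_r(\alpha)|\ge\rho\ge Z^{-A}$.
Then there is a reduced fraction $l/q$ with $q\lesssim\rho^{-5}$ and $|\alpha-l/q|\lesssim\rho^{-5}P^{-5}$.
\end{lemma}

\begin{proof}
We first find a crude approximation to $\alpha$.
Let $U:=Z(2Z)^{r-3A}$.
Separating $3A$ of the prime variables and applying Cauchy's inequality gives
\begin{equation*}
\rho^2\lesssim\EE_{m\sim 3A}\,\EE_{m'\sim 3A}\Bigl|U^{-1}\sum_{1\le x\le U}e\bigl(\alpha(m^5-m'^5)x^5\bigr)\Bigr|.
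\end{equation*}
The terms $m=m'$ contribute $\lesssim Z^{-3A}$.
So $|\sum_{x\le U}e(\alpha nx^5)|\ge UZ^{-2A-1}$ for some integer $1\le n\ll Z^{15A}$.
By Dirichlet's theorem, $\alpha n$ lies within $Z^{64A}/(q_0U^5)$ of a reduced fraction with denominator $q_0\le U^5Z^{-64A}$.
Then \eqref{INEQ:Weyl} forces $q_0\le Z^{64A}$.
So $\alpha=l/q+\beta$ with $\gcd(l,q)=1$, where $q$ and $\lambda:=P^5|\beta|$ are both at most $Z^{80A}$.

We now refine these bounds.
In \eqref{EQN:define-f}, condition on $y$, and on the positions and values of those prime variables that divide $q$.
Let $d$ be the product of these variables.
There are $O(1)$ such patterns of primes, each with probability $\lesssim d^{-1}$.
Those with $d>Z^{A+1}$ contribute $o(\rho)$.
For any other pattern, split the remaining prime variables into two groups, each of size at least $400A$, with products $x_1$ and $x_2$.
Then $x_1$, $x_2$ are independent and coprime to $q$.
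Also, $x_i\in[U_i,2^rU_i]$ for some $U_i\ge Z^{400A}$ with $dU_1U_2\asymp Z^r$, and each value of $x_i$ has probability $\lesssim U_i^{-1}$.

Write $l(yd)^5/q=l'/q'$ in lowest terms.
Let $\beta':=\beta(yd)^5$ and $\lambda':=|\beta'|(U_1U_2)^5\asymp\lambda(y/Z)^5$.
We claim that
\begin{equation}
\label{INEQ:bilinear}
\bigl|\EE_{x_1,x_2}\,e\bigl((l'/q'+\beta')x_1^5x_2^5\bigr)\bigr|^2\lesssim\frac{1}{q'(1+\lambda')}.
\end{equation}
To see this, let $V(n,\tau):=|\EE_{x_2}e((l'n/q'+\beta'U_1^5\tau)x_2^5)|^2$.
By Cauchy's inequality, the left-hand side of \eqref{INEQ:bilinear} is $\lesssim U_1^{-1}\sum_xV(x^5,x^5/U_1^5)$, where $x$ runs over the integers in $[U_1,2^rU_1]$ coprime to $q'$.
Split this sum into classes modulo $q'$, and replace each part by an integral.
The total error is $O(q'(1+\lambda')/U_1)$, which is acceptable.
A unit modulo $q'$ has $\lesssim 1$ fifth roots, so the main term is
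\begin{equation*}
\lesssim\EE_{n\bmod q'}\int_{|\tau|\le 32^r}V(n,\tau)\,d\tau.
\end{equation*}
Majorize the range of $\tau$ by a Fej\'er kernel, and expand the square.
Up to a constant, the result is at most the probability that two independent copies $x_2$, $x_2'$ satisfy $x_2^5\equiv(x_2')^5\bmod{q'}$ and $\lambda'|x_2-x_2'|\le U_2$.
This proves \eqref{INEQ:bilinear}.

Hence $\rho\lesssim d^{-1}\EE_y[(q')^{-1/2}(1+\lambda y^5/Z^5)^{-1/2}]$ for some $d$.
We have
\begin{equation*}
(q')^{-1/2}\le(q')^{-1/5}\le q^{-1/5}d\gcd(q,y),
\end{equation*}
and $\EE_y\gcd(q,y)\lesssim 1$.
So $\rho\lesssim q^{-1/5}$.
Also, $\rho\lesssim\EE_y(1+\lambda y^5/Z^5)^{-1/2}\ll(1+\lambda)^{-1/5}$.
\end{proof}

\section{Main circle-method analysis}
\label{SEC:circle}

Let $A:=10(C+6)$ and $r:=1000A$.
Fix $F=c_1x_1^5+\dots+c_{16}x_{16}^5$.
For $n\in\ZZ$, let
\begin{equation*}
\mathcal R(n):=\int f_r(c_1\alpha)\cdots f_r(c_{16}\alpha)\,e(-n\alpha)\,d\alpha.
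\end{equation*}
If $\mathcal R(n)>0$, then $F(\bm x)=n$ has a solution in positive integers.

Let $S(q,l):=\sum_{x\bmod q}e(lx^5/q)$, and define the singular series
\begin{equation*}
\mathfrak S(n):=\sum_{q\ge 1}\,\sum_{l\bmod q:\,\gcd(l,q)=1}q^{-16}S(q,c_1l)\cdots S(q,c_{16}l)\,e(-ln/q).
\end{equation*}
It converges absolutely and uniformly in $n$, since $S(q,c_il)\ll q^{4/5}$ by \cite[Theorem~4.2]{Vau97}.

Let $\vartheta:=\tau m/Z^r$, where $\tau$ is uniform on $[0,1]$ and $m\sim r$ is independent of $\tau$.
Let $I(\beta):=\EE\,e(\beta\vartheta^5)$, so that $I(\beta)\ll(1+|\beta|)^{-1/5}$.
Define the singular integral
\begin{equation*}
\mathfrak J(n):=\int_\RR I(c_1\beta)\cdots I(c_{16}\beta)\,e(-\beta n/P^5)\,d\beta.
\end{equation*}

\begin{proposition}
\label{PROP:asymptotic}
As $Z\to\infty$, we have $P^5\mathcal R(n)=\mathfrak S(n)\mathfrak J(n)+o(1)$, uniformly in $n$.
\end{proposition}

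\begin{proof}
Let $Q:=Z^{1/10}$.
Let $\mathfrak M$ be the union of the disjoint arcs $|\alpha-l/q|\le QP^{-5}$, over reduced fractions $l/q\in\TT$ with $q\le Q$.

Suppose $\alpha=l/q+\beta P^{-5}\in\mathfrak M$.
Every $m\sim r$ is coprime to $q$, so $S(q,c_ilm^5)=S(q,c_il)$.
Splitting the variable $y$ in \eqref{EQN:define-f} into classes modulo $q$ therefore gives
\begin{equation*}
f_r(c_i\alpha)=q^{-1}S(q,c_il)\,I(c_i\beta)+O(Q^2/Z).
\end{equation*}
Since $|\mathfrak M|\ll Q^3P^{-5}$ and $Q^5/Z\to 0$, the contribution of $\mathfrak M$ to $P^5\mathcal R(n)$ is $\mathfrak S(n)\mathfrak J(n)+o(1)$.

If $\alpha\notin\mathfrak M$, then Lemma~\ref{LEM:very-large}, applied to $c_i\alpha$, shows that $|f_r(c_i\alpha)|\le Z^{-1/60}$ for every $i$.
So by H\"older's inequality, it remains to prove that
\begin{equation}
\label{INEQ:minor}
\int_{|f_r|\le Z^{-1/60}}|f_r(\alpha)|^{16}\,d\alpha=o(P^{-5}).
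\end{equation}
Split the integral into ranges $\rho\le|f_r|<2\rho$, with $\rho\in 2^{\ZZ}Z^{-A}$.
If $\rho\ge Z^{-A}$, then Lemma~\ref{LEM:very-large} gives $|E_r(\rho)|\lesssim\rho^{-15}P^{-5}$.
These ranges contribute $\lesssim Z^{-1/60}P^{-5}$.
If $\rho<Z^{-A}$, then Theorem~\ref{THM:large-values} gives $|E_r(\rho)|\lesssim\rho^{-15.9}Z^{C+5}P^{-5}$.
These ranges contribute $\lesssim Z^{-A/10+C+5}P^{-5}=Z^{-1}P^{-5}$.
So \eqref{INEQ:minor} holds.
\end{proof}

By Fourier inversion, $\mathfrak J(n)$ is the value at $n/P^5$ of the continuous density of $F(\vartheta_1,\dots,\vartheta_{16})$, where the $\vartheta_i$ are independent copies of $\vartheta$.
Since $1\le m/Z^r\le 2^r$, the density of $\vartheta$ is at least $2^{-r}$ on $[0,1]$.
Therefore
\begin{equation}
\label{INEQ:singular-integral}
\mathfrak J(n)\ge 2^{-16r}\sigma_\infty(n/P^5),
\end{equation}
where $\sigma_\infty$ is the continuous density of $F(\bm\tau)$ for $\bm\tau$ uniform on $[0,1]^{16}$.
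The function $\sigma_\infty$ does not depend on $Z$, and is positive on the interior of $F([0,1]^{16})$.

\begin{proof}[Proof of Theorem~\ref{THM:forms}]
We may assume that there are exactly $16$ variables, all with nonzero coefficients.
After changing the signs of $x_1$, $x_2$ if necessary, we have $c_1>0>c_2$.
Then $\mathfrak J(0)\gg 1$ by \eqref{INEQ:singular-integral}.
By Proposition~\ref{PROP:local}, the form $F$ has a nontrivial zero over every $\QQ_p$, and such a zero is automatically nonsingular.
So every factor of the absolutely convergent Euler product for $\mathfrak S(0)$ is positive, whence $\mathfrak S(0)>0$.
Proposition~\ref{PROP:asymptotic} now gives $\mathcal R(0)>0$ for large $Z$.
Thus $G^\ast(5)\le 16$, and \eqref{EQN:anisotropic} gives equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:waring}]
Let $c_1=\dots=c_{16}=1$.
Given a large integer $n$, choose $Z$ so that $P^5=n$.
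Then $\mathfrak J(n)\gg 1$ by \eqref{INEQ:singular-integral}, and $\mathfrak S(n)\gg 1$ uniformly in $n$ by \cite[Theorem~4.6]{Vau97}.
So $\mathcal R(n)>0$ by Proposition~\ref{PROP:asymptotic}.
\end{proof}

\end{document}
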